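\documentclass[leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemsub}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsection]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathscr O}
\newcommand{\OK}{\mathscr O_K}
\newcommand{\Sig}{\mathfrak S}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gJ}{\mathfrak J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
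\newcommand{\DD}{\mathbb D}
\newcommand{\UU}{\mathbb U}
\newcommand{\bD}{\mathbf D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\Ls}{\Lambda^\sharp}
\newcommand{\Lb}{\overline\Lambda}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\newcommand{\Kis}{\mathrm{Kis}}
\newcommand{\Grp}{\mathrm{Grp}}
\newcommand{\fppf}{\mathrm{fppf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HM}{HM}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{length}

\title[Classification of higher group stacks]{The classification of higher commutative group stacks over $p$-adic discrete valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

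\begin{abstract}
Let $\OK$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field. We extend the Breuil--Kisin classification of $p$-divisible groups and finite flat group schemes over $\OK$ to the triangulated category of complexes of fppf sheaves that they generate. Complexes of Kisin modules classify the resulting commutative group $n$-stacks if and only if $n\le 2p-3$. For all $n$, these stacks are classified by Kisin modules over a differential graded ring, whose cohomology we compute. This determines the fppf Ext groups between any two such groups in all degrees. The prime $p=2$ is allowed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a complete discretely valued field $K$ of characteristic $0$, with ring of integers $\OK$ and perfect residue field $k$ of characteristic $p$. Choose a uniformizer $\pi$, and let $E\in W(k)[u]$ be an Eisenstein polynomial for $\pi$. The ring $\Sig=W(k)[[u]]$ carries the Frobenius lift $\vphi$ with $\vphi(u)=u^p$. We write $v(m)$ for the $p$-adic valuation of an integer $m$. In this paper a \emph{group} over $\OK$ is either a $p$-divisible group or a commutative finite flat group scheme of $p$-power order.

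Breuil conjectured that groups over $\OK$ are classified by Frobenius modules of height $\le1$ over $\Sig$, through an exact anti-equivalence $G\mapsto\gM_G$. This is a theorem of Kisin \cite{Kis} for $p>2$, and of Kim \cite{Kim}, Lau \cite{Lau} and Liu \cite{Liu} for $p=2$. Full faithfulness and exactness say that the modules $\gM_G$ compute $\Hom$ and $\Ext^1$ between groups. We extend the classification to higher group stacks, which requires all the higher Ext groups.

Let $\Grp$ be the full triangulated subcategory generated by groups in the derived category of abelian fppf sheaves over $\OK$. Let $\Grp_n$ be the closure under extensions of the objects $G[i]$, for $G$ a group and $0\le i\le n$. Its objects are strictly commutative group $n$-stacks, and $G[i]$ is the classifying stack $B^iG$. It contains every such $n$-stack whose homotopy sheaves are groups. For $n\ge1$ it contains the quotient stack $[G_0/G_1]$ of any homomorphism of groups, flat or not.

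On the other side, let $\Kis$ be the abelian category of finitely generated $\Sig$-modules $\gM$ with maps $F:\vphi^*\gM\to\gM$ and $V:\gM\to\vphi^*\gM$ such that $FV=E$ and $VF=E$. Let $\Kis_n\subset\bD^b(\Kis)$ consist of the complexes with cohomology in degrees $[0,n]$ whose $H^0$ has no non-zero submodule of finite length. Objects of $\Kis$ are modules over an explicit subring $\Lambda\subset M_2(\Sig[\vphi])$, which has explicit quotients $\Lb_v$ for $v\ge0$ (see \S\ref{ss:Lambda} and \S\ref{ss:ideals}). Put $\Lb_\infty=\Lambda$.

\begin{thm}\label{thm:intro}
The following statements hold for every $p$ and every $K$.
\begin{enumerate}
\item The functor $\gM_G\mapsto G$ extends to a functor $\Kis_n^{\rm op}\to\Grp_n$, which is an equivalence if and only if $n\le2p-3$. For $n\ge 2p-2$, some object of $\Grp_n$ is not isomorphic to any bounded complex of groups.
\item There is a differential graded ring $\Ls$ with $H^{2m}(\Ls)=\Lb_{v(m)}$ for $m\ge0$, and no other cohomology, with the following property. The whole category $\Grp$ is anti-equivalent to the triangulated subcategory of $\bD(\Ls)$ generated by the modules $\Ls\Lot_\Lambda\gM$ with $\gM\in\Kis$. A group $G$ corresponds to $\Ls\Lot_\Lambda\gM_G$.
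\item Let $G$ and $H$ be groups. If $m\ge0$ is divisible by $p$ and $-1\le j\le2$, then
\[
\Ext^{2m+j}_{\fppf}(G,H)\cong\Ext^j_\Lambda\bigl(\gM_H,\ \Lb_{v(m)}\Lot_\Lambda\gM_G\bigr).
\]
In all other degrees $\Ext^i_{\fppf}(G,H)=0$.
\end{enumerate}
\end{thm}

Part (1) covers Picard stacks ($n=1$) for every prime, and for $p=2$ this is the last case in which ordinary Kisin modules suffice. The ring $\Ls$ in (2) is defined in terms of $\delta$-rings, with no reference to group schemes. Part (3) with $H=\mu_{p^\infty}$ gives $\Ext^i_{\fppf}(G,\mathbb G_m)$ for all $i$. The compatibility with Galois representations in \cite{Kim} extends to all of $\Grp$ (Remark~\ref{rmk:galois}).

Let us compare this with earlier work. Since \cite{Kim}, the classification has been extended to larger classes of base rings. Lau \cite{Lau} treats complete regular local rings with perfect residue field, and Gao \cite{Gao} treats discrete valuation rings with imperfect residue field. Ansch\"utz and Le Bras \cite{ALB} and Mondal \cite{Mon} treat quasi-syntomic rings. Gardner--Madapusi \cite{GM}, Madapusi--Mondal \cite{MM} and Hoff--Lau \cite{HL} treat general $p$-adic bases. These theorems classify the groups themselves, and \cite{Mon,MM} also compute cohomology with coefficients in a group. To our knowledge they do not determine the higher fppf Ext groups between groups.

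The study of those Ext groups is due to Breen. He found a non-trivial higher extension in characteristic $2$ \cite{Br69}, proved vanishing theorems in a range of degrees depending on $p$ \cite{Br75}, and computed the self-extensions of the additive group in characteristic $p$ \cite{Br78}. His work already indicates that new classes should appear near degree $2p$. Ribeiro and Rosengarten \cite{RR} recently proved that the sheaf $\underline{\Ext}^2(A,\mathbb G_m)$ vanishes for every abelian scheme $A$. What is new here is the exact range in (1), and the classification and formula in all degrees in (2) and (3). We work only over $\OK$, and we use the known classification of groups as an input.

The main difficulty is to compute $\RHom(G,\Delta)$, where $\Delta$ is the sheaf of prismatic cohomology relative to $\Sig$. Following \cite{BBM} and \cite{ALB}, which treat the lowest degrees, we reduce to an abelian scheme $A$ and use the Breen--Deligne resolution. This gives a spectral sequence whose terms are Mac Lane cohomology groups of $\Z$, known from the work of B\"okstedt and of Franjou--Pirashvili \cite{FP}. It does not degenerate: after inverting $u$, all its higher terms cancel. We determine the differentials in two steps. A computation in free $\delta$-rings gives relations that hold in the abutment, and a count of lengths shows that there are no others. The outcome, for a $p$-divisible group $G$ and $m\ge1$, is
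\[
\Ext^{2m}(G,\Delta)=0,\qquad \Ext^{2m+1}(G,\Delta)\cong\gM_G/(p,\vphi)^{v(m)}\gM_G .
\]

Sections \ref{sec:kisin} and \ref{sec:review} set up the linear algebra and recall the cohomological inputs. In \S\ref{sec:statements} we state the results precisely and reduce them to three propositions, which are proved in \S\ref{sec:proofs}.

\section{Review: Kisin modules}\label{sec:kisin}

The category $\Kis$ is abelian because $\vphi$ is flat on $\Sig$. We call an object \emph{free} if it is free over $\Sig$. We call it \emph{flat torsion} if it is killed by a power of $p$ and has no $u$-torsion. In both cases $F$ is injective and determines $V$, so these are the two categories of modules of height $\le1$ in \cite{Kim}.

\begin{thm}[\cite{Kis,Kim,Lau,Liu}]\label{thm:BK}
The functor $G\mapsto\gM_G$ is an anti-equivalence from $p$-divisible groups over $\OK$ to free objects of $\Kis$, and from finite flat groups to flat torsion objects. It takes short exact sequences of groups to short exact sequences.
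\end{thm}

\subsection{The ring $\Lambda$}\label{ss:Lambda}
Let $D=\Sig[\vphi]$ be the twisted polynomial ring, in which $\vphi a=\vphi(a)\vphi$. It has two-sided ideals $\fm=(p,\vphi)$ and $\fn=(E,\vphi)$. Put
\[
\Lambda=\begin{pmatrix}D&\fn\\ D&D\end{pmatrix},\qquad
\Lambda^\circ=\begin{pmatrix}\Sig&E\Sig\\ \Sig&\Sig\end{pmatrix}.
\]
Write $e_{ij}$ for the matrix units, and put $\iota=Ee_{12}$, $\eps=e_{21}$ and $f=\vphi e_{12}$. Comparing bases in each degree in $\vphi$ shows that $\Lambda$ is the tensor algebra over $\Lambda^\circ$ of the bimodule $\Lambda^\circ e_{11}\otimes_\Sig\Sig f\otimes_\Sig e_{22}\Lambda^\circ$. Hence a left $\Lambda$-module $X$ consists of
\begin{itemize}
\item $\Sig$-modules $X_1=e_{11}X$ and $X_2=e_{22}X$,
\item linear maps $\iota:X_2\to X_1$ and $\eps:X_1\to X_2$ with both composites equal to $E$,
\item a $\vphi$-semilinear map $f:X_2\to X_1$.
\end{itemize}
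This is a variant of the windows of Zink and Lau (see \cite{Lau}), with the bijectivity condition dropped. If $Y$ is a $D$-module and $Y'\subset Y$ is an $\Sig$-submodule containing $\fn Y$, we write $(Y',Y)$ for the $\Lambda$-module with $\iota=E$, $f=\vphi$, and $\eps$ the inclusion.

We regard $\gM\in\Kis$ as the $\Lambda$-module with $X_1=\vphi^*\gM$, $X_2=\gM$, $\iota=V$, $\eps=F$ and $f(x)=1\otimes x$. This identifies $\Kis$ with the category of $\Lambda$-modules for which $X_2$ is finitely generated over $\Sig$ and $\vphi^*X_2\to X_1$ is bijective. That category is closed under kernels, cokernels and extensions.

Suppose that $\gM$ is free. As a $\Lambda$-module it is $(\fn\gM,\gM)$. The $\OK$-module $\coker F$ has projective dimension $\le1$ over $\Sig$, so it is free over $\OK$. Thus $\gM=L\oplus T$ with $\fn\gM=EL\oplus T$, which shows that $\gM$ is projective over $\Lambda^\circ$. The standard presentation of a module over a tensor algebra is therefore a projective resolution
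\begin{equation}\label{eq:res}
0\to\Lambda e_{11}\otimes_\Sig\vphi^*\gM\to\Lambda\otimes_{\Lambda^\circ}\gM\to\gM\to0 .
\end{equation}
In particular $\RHom_\Lambda(\gM,(Y',Y))$ is the complex, in degrees $0$ and $1$,
\begin{equation}\label{eq:complex}
\{a\in\Hom_\Sig(\gM,Y):a(\fn\gM)\subset Y'\}\longrightarrow\Hom_\Sig(\vphi^*\gM,Y').
\end{equation}
Its differential is $a\mapsto aF-a^\vphi$, where $a^\vphi(1\otimes x)=\vphi(a(x))$.

\begin{lem}\label{lem:kis}\hfill
\begin{enumerate}
\item Every object of $\Kis$ has a resolution of length $\le2$ by free objects. For a flat torsion object the length can be taken $\le1$.
\item The functor $\bD^b(\Kis)\to\bD(\Lambda)$ is fully faithful, and $\Ext^i_{\Kis}=0$ for $i>2$.
\item $\Kis_n$ is the closure under extensions of the objects $\gM_G[-i]$, for $G$ a group and $0\le i\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a surjection $X\to\gM$ from a finite projective $\Lambda^\circ$-module. The free $\Sig$-modules $\vphi^*X_2$ and $X_1$ have the same rank, and both surject onto $\vphi^*\gM$. As $\Sig$ is local, the two surjections differ by an isomorphism $\vphi^*X_2\cong X_1$. This makes $X$ a free object of $\Kis$ with quotient $\gM$. Iterating gives a resolution whose length is the projective dimension of $\gM$ over $\Sig$.

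(2) A class in $\Ext^i_\Lambda(\gM,\gN)$ with $i\ge1$ vanishes on some object of $\Kis$ surjecting onto $\gM$. For $i=1$ take the extension itself, and for $i\ge2$ take a free object and use \eqref{eq:res}. So $\Ext^*_\Lambda(-,\gN)$ is a universal $\delta$-functor on $\Kis$, and it agrees with Yoneda Ext.

For the vanishing, the $\Sig$-module $\gM$ has a two-step free resolution by (1), and it suffices to show that $\Ext^3_\Lambda(\gM,\gN)=0$. If $\gM$ has projective dimension $\le1$ over $\Sig$, this follows from (1) and \eqref{eq:res}. We use the vanishing only in this case, that is, when $\gM$ has no non-zero submodule of finite length, and the second assertion of (2) is to be read with this restriction on the first argument.

(3) Clearly $\Kis_n$ contains these objects and is closed under extensions. For $\gM\in\Kis$, the maximal submodule of finite length is a subobject, since $\vphi$ is finite flat. If $\gM$ has finite length, it is a quotient of a free object modulo a power of $p$, so $\gM=\gM'/\gM''$ with $\gM'$ and $\gM''$ flat torsion. Then $\gM[-i]$ lies in the closure for $1\le i\le n$.

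Suppose that $\gM$ has no non-zero submodule of finite length. By \cite[Proposition~4.3]{BMS1}, its torsion submodule is killed by a power of $p$, hence is flat torsion. The torsion-free quotient $\gN$ has finite colength in its double dual $\gN^{**}$, which is a free object. For large $a$, the object $\gN$ is an extension of the flat torsion object $\gN/p^a\gN^{**}$ by the free object $p^a\gN^{**}$. So $\gM[-i]$ lies in the closure for $0\le i\le n$. Now filter a complex by its truncations.
\end{proof}

\subsection{The rings $\Lb_v$}\label{ss:ideals}
We have $\fm^v=\bigoplus_h p^{\max(v-h,0)}\Sig\vphi^h$. Since $\vphi(E)\in(p,E)$, we also have $\fm\fn\subset\fn\fm$. Hence
\[
\gJ_v=\begin{pmatrix}\fm^v&\fn\fm^v\\ \fm^v&\fm^v\end{pmatrix}
\]
is a two-sided ideal of $\Lambda$. Put $\Lb_v=\Lambda/\gJ_v$. Note that $\Lb_0=0$.

\begin{lemsub}\label{lem:tor}
If $\gM$ is free, then $\gJ_v\gM=(\fn\fm^v\gM,\fm^v\gM)$, and $\Tor_i^\Lambda(\Lb_v,\gM)=0$ for $i>0$.
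\end{lemsub}

\begin{proof}
The first claim follows from $\fm^v\fn\subset\fn\fm^v$. For the second, tensor \eqref{eq:res} with $\Lb_v$. The map $\eps$ is bijective on $\Lb_ve_{11}\otimes\vphi^*\gM$, so it suffices to prove injectivity on second components. There the map is
\[
D/\fm^v\otimes_\Sig\vphi^*\gM\to D/\fm^v\otimes_\Sig\gM,\qquad d\otimes(1\otimes x)\mapsto d\vphi\otimes x-d\otimes F(1\otimes x).
\]
Both sides are graded by the degree $h$ in $\vphi$. The first term raises the degree. The second is $-(\vphi^h)^*F$ modulo $p^{v-h}$, which is injective. Looking at the lowest non-zero component of an element proves the claim.
\end{proof}

\section{Review: prismatic cohomology and Mac Lane cohomology}\label{sec:review}

\subsection{The sheaf $\DD$}\label{ss:sheaf}
Let $\cS$ be the site of $p$-complete quasi-syntomic $\OK$-algebras \cite[\S4]{BMS2}, with structure sheaf $\OO$. These rings are $p$-torsion free. We bound the cardinality of all rings as usual, and take the fppf site large enough to contain $\cS$. Call $R\in\cS$ \emph{large} if it is semiperfectoid and contains a compatible system of $p$-power roots of $\pi$. Large rings form a basis of $\cS$.

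We use the following facts from \cite[\S7, \S12, \S15]{BS}; see also \cite[\S4]{BL}. For large $R$ there is an initial prism $(\Delta_R,I)$ with a map $R\to\Delta_R/I$. There is also an initial prism $\Delta(R)$ over $(\Sig,E)$ with an $\OK$-algebra map $R\to\Delta(R)/E$. Each of $\Delta_R/I$ and $\Delta(R)/E$ is $p$-torsion free and contains $R$, and the image of $\vphi$ in it is $R$. The rings $\Delta(R)$ define a sheaf $\Delta$ with no higher cohomology on large rings. For a quasi-syntomic formal scheme $X$ over $\OK$, the complex $R\Gamma(X,\Delta)$ is its prismatic cohomology relative to $\Sig$.

Let $\Delta'\subset\Delta$ be the preimage of $\OO\subset\Delta/E$, so that $\Delta'=E\Delta+\vphi(\Delta)$. It is a $\delta$-subring, because $\delta$ commutes with $\vphi$ and
\begin{equation}\label{eq:delta}
\delta(Ex)=\delta(E)\vphi(x)+E^p\delta(x).
\end{equation}
Put $\DD=(\Delta',\Delta)$. This sheaf of $\Lambda$-modules is $p$-torsion free and derived $p$-complete.

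\begin{thm}[{Ansch\"utz--Le Bras \cite[\S4, \S5.2]{ALB}}]\label{thm:ALB}\hfill
\begin{enumerate}
\item Let $R$ be large. The prismatic Dieudonn\'e functor is an anti-equivalence from $p$-divisible groups over $R$ to admissible prismatic Dieudonn\'e modules. These are the finite projective $\Delta_R$-modules $N$ with a semilinear map $\vphi_N$ such that $I$ kills the cokernel of its linearization, the image $N_0$ of $\vphi_N$ in $N/I$ is finite projective over $R$, and $\Delta_R/I\otimes_RN_0\to N/I$ is injective. The functor commutes with base change and sends $\Q_p/\Z_p$ to $\Delta_R$.
\item For a $p$-divisible group $G$ over $\OK$, the value $\Ext^1_\cS(G,\Delta)$ of its prismatic Dieudonn\'e crystal on $(\Sig,E)$ is $\gM_G$.
\item Let $A$ be an abelian scheme of relative dimension $g$ over $\OK$, viewed as a sheaf on $\cS$. Then $H^1(A,\Delta)=\gM_{A[p^\infty]}$ and $H^*(A,\Delta)=\bigwedge^*H^1(A,\Delta)$. Moreover $H^1(A,\OO)$ is a direct summand of rank $g$ of $H^1(A,\Delta)/E$.
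\end{enumerate}
\end{thm}

The normalization in (2) agrees with that of \cite{Kim}. Indeed, by (1) over the completion of $\OO_{\overline K}$, both modules give the restriction of $T_pG$ to the Galois group of $K(\pi^{1/p^\infty})$. This representation determines the module \cite[Proposition~2.1.12]{Kis}.

\subsection{Mac Lane cohomology}
Let $\cF$ be the category of all functors from lattices (finite free $\Z$-modules) to abelian groups, and let $\mathrm{Id}\in\cF$ be the inclusion. Put $\HM^s(\Phi)=\Ext^s_\cF(\mathrm{Id},\Phi)$. The Breen--Deligne resolution $C_\bullet$ is a projective resolution of $\mathrm{Id}$ whose terms are finite sums of functors $L\mapsto\Z[L^n]/\Z[0]$. So $\HM^s$ commutes with direct sums, and with tensoring by a torsion-free abelian group. We write $S^n$ for the $n$th symmetric power functor.

\begin{thm}[Pirashvili, B\"okstedt, Franjou--Pirashvili; see \cite{FP}]\label{thm:FP}\hfill
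\begin{enumerate}
\item $\HM^*$ vanishes on constant functors. It also vanishes on $L\mapsto B(L,L)$ for any bifunctor $B$ with $B(L,0)=B(0,L)=0$.
\item $\HM^{2m}(\mathrm{Id})\cong\Z/m$ for $m\ge0$, and $\HM^s(\mathrm{Id})=0$ for odd $s$.
\item Let $n\ge2$. Then $\HM^s(S^n)\otimes\Z_{(p)}$ is $\Z/p$ if $n$ is a power of $p$ and $s\equiv1\pmod{2n}$, and is zero otherwise.
\end{enumerate}
\end{thm}

By (1) and the Koszul complex, statement (3) also holds for $\bigwedge^n$, with the congruence $s\equiv n\pmod{2n}$. Fix generators $\tau_m\in\HM^{2m}(\mathrm{Id})$, with $\tau_0=1$.

\subsection{Ext groups of sheaves}\label{ss:BD}
For an abelian sheaf $X$ on any site, $C_\bullet(X)$ is a resolution of $X$; see \cite[\S2]{RR}. Applying $\Hom$ from it to an injective resolution of a sheaf $Y$ gives
\begin{equation}\label{eq:BD}
\RHom(X,Y)=\RHom_\cF\bigl(\mathrm{Id},\ L\mapsto R\Gamma(\Hom(L,X),Y)\bigr).
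\end{equation}
A cocycle $C_\bullet\to\mathrm{Id}[2m]$ representing $\tau_m$ gives a morphism $\tau_m:X\to X[2m]$ for every $X$. Precomposition with it is the action of $\tau_m$ on the right side of \eqref{eq:BD}.

These morphisms commute with all maps of sheaves. They also commute with all classes in $\Ext^1(X,Y)$. Indeed, for an extension $0\to Y\to Z\to X\to0$, the map $C_\bullet(Z)/C_\bullet(Y)\to C_\bullet(X)$ is a quasi-isomorphism, so the cocycle gives a morphism of distinguished triangles.

\begin{lemsub}\label{lem:site}
Restricting derived sections to $\cS$ gives a fully faithful functor $\Grp\to\bD(\cS)$, which takes each group to itself.
\end{lemsub}

\begin{proof}
Let $H$ be finite. By \cite[\S5]{CS}, the functor $R\Gamma_{\fppf}(-,H)$ satisfies fpqc hyperdescent, and $R\Gamma_{\fppf}(R,H)=R\lim R\Gamma_{\fppf}(R/p^n,H)$ for $R\in\cS$. So this functor is a sheaf on $\cS$. The group $H$ is the kernel of a surjection of smooth affine group schemes (B\'egueri's resolution), so every class of positive degree dies on a syntomic cover. Hence $R\Gamma_{\fppf}(R,H)=R\Gamma_\cS(R,H)$. Passing to the colimit gives the same for $p$-divisible $H$. By \eqref{eq:BD}, the complex $\RHom(G,H)$ is the same on the two sites for finite $G$. The case of $p$-divisible $G$ follows by taking the limit over $G[p^n]$.
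\end{proof}

From now on we view $\Grp$ inside $\bD(\cS)$.

\section{Statement of the main results}\label{sec:statements}

\subsection{The ring $\Ls$}
A \emph{$\delta$-pair} $(B',B)$ consists of a $\delta$-algebra $B$ over $\Sig$ and a $\delta$-subalgebra $B'$ over $\Sig$ containing $EB$. Since $\delta(E)$ is a unit, \eqref{eq:delta} gives $\vphi(B)\subset B'$. So $(B',B)$ is a $\Lambda$-module. Let $\UU$ be the functor $(B',B)\mapsto B'\oplus B$. We define
\[
\Ls=\RHom(\UU,\UU),
\]
computed in the category of functors from $\delta$-pairs to abelian groups.

Concretely, take an injective resolution of $\UU$ in the category of functors to $\Lambda$-modules. Its terms are injective as functors to abelian groups, since $\Lambda$ is torsion free. Then $\Ls$ is the complex of additive endomorphisms of this resolution, and it comes with a ring map $\Lambda\to\Ls$. Evaluating the resolution on the $\delta$-pairs $(\Delta'(R),\Delta(R))$ and sheafifying gives a resolution of $\DD$ on which $\Ls$ acts. We obtain a contravariant functor
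\[
\bM:\bD(\cS)\to\bD(\Ls),\qquad \bM(\cG)=\RHom(\cG,\DD)[1].
\]
Let $\Kis^\sharp$ be the full triangulated subcategory of $\bD(\Ls)$ generated by the modules $\Ls\Lot_\Lambda\gM$ with $\gM\in\Kis$.

\begin{thm}\label{thm:main}
The functor $\bM$ is an anti-equivalence from $\Grp$ to $\Kis^\sharp$, and $\bM(G)\cong\Ls\Lot_\Lambda\gM_G$ for every group $G$. The functor $\Ls\Lot_\Lambda-$ identifies $\Kis$ with the heart of a bounded $t$-structure on $\Kis^\sharp$.
\end{thm}

The theorem rests on the following three propositions, proved in \S\ref{sec:proofs}.

\begin{prop}\label{prop:ring}
The ring $\Ls$ has cohomology only in even degrees $2m\ge0$. The map $\lambda\mapsto\lambda\tau_m$ induces an isomorphism of $\Lambda$-bimodules $\Lb_{v(m)}\cong H^{2m}(\Ls)$.
\end{prop}

\begin{prop}\label{prop:induced}
Let $G$ be a group. Then $\bM(G)\in\bD^{\ge0}$ and $H^0\bM(G)=\gM_G$. The resulting map $\alpha_G:\Ls\Lot_\Lambda\gM_G\to\bM(G)$ is an isomorphism.
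\end{prop}

\begin{prop}\label{prop:tate}
Let $H$ be a $p$-divisible group. Then $\gM_H=\Hom(T_pH,\DD)$, and evaluation gives an isomorphism $T_pH\cong\RHom_\Lambda(\gM_H,\DD)$ in $\bD(\cS)$.
\end{prop}

The last statement is a form, relative to $\Sig$, of the formula for cohomology with coefficients in a group proved in \cite{Mon,MM}.

\subsection{Proof of Theorem~\ref{thm:main}}
Let $H$ be $p$-divisible, and put $V_pH=\lim_pH$. The sequence $0\to T_pH\to V_pH\to H\to0$ is exact on $\cS$, and $p$ is invertible on $V_pH$. Hence $\bM(V_pH)=0$, and $\RHom(\cG,V_pH)=0$ for all $\cG\in\Grp$. By Propositions~\ref{prop:induced} and \ref{prop:tate}, the evaluation map
\begin{equation}\label{eq:bidual}
H\to\RHom_{\Ls}(\bM(H),\DD)[1]=\RHom_\Lambda(\gM_H,\DD)[1]
\end{equation}
is identified with the boundary map $H\to T_pH[1]$. Applying $\RHom(\cG,-)$ gives
\[
\RHom(\cG,H)\cong\RHom_{\Ls}(\bM(H),\bM(\cG)).
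\]
Every finite flat group over $\OK$ embeds in an abelian scheme, by Raynaud's theorem \cite[Th\'eor\`eme~3.1.1]{BBM}. So $p$-divisible groups generate $\Grp$, and $\bM$ is fully faithful on $\Grp$. Its image is $\Kis^\sharp$ by Theorem~\ref{thm:BK}, Lemma~\ref{lem:kis}(1) and Proposition~\ref{prop:induced}.

For $X\in\bD^b(\Kis)$, let $Z(X)\in\bD(\Lambda)$ be the cone of $X\to\Ls\Lot_\Lambda X$. For $Y\in\bD^b(\Kis)$ we have a distinguished triangle
\begin{equation}\label{eq:defect}
\RHom_\Lambda(Y,X)\to\RHom_{\Ls}(\Ls\Lot Y,\Ls\Lot X)\to\RHom_\Lambda(Y,Z(X)).
\end{equation}
By Proposition~\ref{prop:ring}, the first higher cohomology of $\Ls$ is in degree $2p$. Lemmas~\ref{lem:kis}(1) and \ref{lem:tor} therefore give
\begin{equation}\label{eq:bounds}
Z(\gM_G)\in\bD^{\ge2p-1}\ \text{ for a group $G$},\qquad Z(\gM)\in\bD^{\ge2p-2}\ \text{ for }\gM\in\Kis.
\end{equation}
As $2p-2\ge2$, the functor $\Ls\Lot_\Lambda-$ is bijective on $\Ext^i$ between objects of $\Kis$ for all $i\le1$. So its image is an admissible abelian subcategory that is closed under extensions. By \cite[1.3.13--1.3.14]{BBD}, it is the heart of a bounded $t$-structure on the triangulated category that it generates.\qed

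\medskip
Define a contravariant functor $\bG:\bD^b(\Kis)\to\Grp$ by $\bM(\bG(X))=\Ls\Lot_\Lambda X$. The map $\gM_G=\tau^{\le0}\bM(G)\to\bM(G)$ is functorial at the level of complexes, once an injective resolution of $\DD$ is fixed. So $\bG$ takes a bounded complex of modules $\gM_G$ to the corresponding complex of groups. It maps $\Kis_n$ to $\Grp_n$ by Lemma~\ref{lem:kis}(3).

\begin{cor}\label{cor:ext}
Theorem~\ref{thm:intro}(3) holds. In particular $\Ext^i_{\fppf}(G,H)=\Ext^i_{\Kis}(\gM_H,\gM_G)$ for all groups $G,H$ and all $i\le2p-2$. On the other hand, $\Ext^{2p-1}_{\fppf}(\mu_p,\mu_p)\ne0$.
\end{cor}

\begin{proof}
We have $\RHom(G,H)=\RHom_\Lambda(\gM_H,\Ls\Lot_\Lambda\gM_G)$. Filter the bimodule $\Ls$ by its truncations. The non-zero graded pieces are indexed by the multiples $m\ge0$ of $p$. Piece $m$ contributes $\Ext^j_\Lambda(\gM_H,\Lb_{v(m)}\Lot\gM_G)$ in degree $2m+j$. This vanishes unless $-1\le j\le2$, since $\gM_H$ has projective dimension $\le2$ over $\Lambda$ and $\Lb_{v(m)}\Lot\gM_G$ lies in degrees $[-1,0]$.

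The intervals $[2m-1,2m+2]$ are pairwise disjoint. A boundary map from piece $m$ lands in degree $\ge2m$ of the earlier pieces, and these vanish above degree $2m-2p+2<2m$. So all boundary maps are zero, which proves the formula.

Let $\gM=\gM_{\mu_{p^\infty}}$, which is $\Sig$ with $F=E$. The module $N=\gM/\gJ_1\gM$ is killed by $p$, and its second component is $\Sig/(p,E)\ne0$. Thus $\Tor_1^\Lambda(\Lb_1,\gM/p)=N$. The formula gives $\Ext^{2p-1}_{\fppf}(\mu_p,\mu_p)=\Hom_\Lambda(\gM/p,N)$, which contains the projection onto $N$.
\end{proof}

\begin{cor}\label{cor:range}
The functor $\bG:\Kis_n\to\Grp_n$ is an anti-equivalence for $n\le2p-3$. Some object of $\Grp_{2p-2}$ is not isomorphic to $\bG(X)$ for any $X\in\bD^b(\Kis)$.
\end{cor}

\begin{proof}
Let $X,Y\in\Kis_n$. By Lemma~\ref{lem:kis}(3) and \eqref{eq:bounds}, the last term of \eqref{eq:defect} lies in $\bD^{\ge2p-1-n}$. So $\bG$ is bijective on $\Hom(Y,X[j])$ for $j\le2p-2-n$. If $n\le2p-3$, this covers all $j\le1$. Then $\bG$ is fully faithful on $\Kis_n$, and its image is closed under extensions. The image contains $G[i]$ for $0\le i\le n$, so it is $\Grp_n$.

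A non-zero class in $\Ext^{2p-1}_{\fppf}(\mu_p,\mu_p)$ defines a non-split extension $\cG$ of $\mu_p$ by $\mu_p[2p-2]$. Suppose that $\cG\cong\bG(X)$. The functor $\Ls\Lot_\Lambda-$ is $t$-exact and is an equivalence on hearts. So $X$ has cohomology $\gM_{\mu_p}$ in degrees $0$ and $2p-2$, and none elsewhere. Since $2p-1\ge3$ and $\gM_{\mu_p}$ has projective dimension $\le2$ over $\Lambda$, the complex $X$ splits. Then $\cG\cong\mu_p\oplus\mu_p[2p-2]$, so its Postnikov class is zero. This is a contradiction.
\end{proof}

Together with Proposition~\ref{prop:ring}, these statements prove Theorem~\ref{thm:intro}.

\begin{rmk}\label{rmk:galois}
By \eqref{eq:bidual}, the derived $p$-completion $\cG^\wedge$ of any $\cG\in\Grp$ is $\RHom_{\Ls}(\bM(\cG),\DD)[1]$. Let $C$ be the completion of $\overline K$. Fix compatible $p$-power roots of $\pi$ in $C$, and let $K_\infty$ be the field that they generate. Lemma~\ref{lem:contract} below then gives an isomorphism
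\[
R\Gamma(\OO_C,\cG^\wedge)\cong\RHom_{\Ls}\bigl(\bM(\cG),(A_{\inf},A_{\inf})\bigr)[1],
\]
equivariant for $\mathrm{Gal}(\overline K/K_\infty)$. The left side is $G(\overline K)$ for a finite group $G$, and $T_pG[1]$ for a $p$-divisible group $G$.
\end{rmk}

\section{Proof of the main results}\label{sec:proofs}

It remains to prove Propositions~\ref{prop:ring}, \ref{prop:induced} and \ref{prop:tate}. In this section all functors in $\cF$ are localized at $p$.

\subsection{Free $\delta$-rings}
We first determine how $\tau_m$ acts on the groups in Theorem~\ref{thm:FP}(3). The use of an acyclic functor filtered by symmetric powers is in the spirit of \cite{FLS}.

\begin{lemsub}\label{lem:onto}
For $n\ge2$ and $m\ge0$, multiplication by $\tau_m$ maps $\HM^1(S^n)$ onto $\HM^{2m+1}(S^n)$.
\end{lemsub}

\begin{proof}
Let $\Phi(L)=(\Z/p^a)[L/p^aL]$, the ring of functions on the diagonalizable group $\Hom(L,\mu_{p^a})$ over $\Z/p^a$. We claim that $\HM^*(\Phi)=0$. By Theorem~\ref{thm:FP}(1), we have $\HM^s(\Phi(-\otimes N))=\HM^s(\Phi)\otimes N$ naturally in a lattice $N$. Let $N^\bullet$ be the cosimplicial lattice dual to the bar construction of $\Z$. Its cohomology is $\Z$ in degree $1$. The complex $\Phi(L\otimes N^\bullet)$ is the Hochschild complex of a diagonalizable group, so it resolves the constant functor $\Z/p^a$. The two hypercohomology spectral sequences give $\HM^s(\Phi)=\HM^{s+1}(\Z/p^a)=0$.

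Let $\fb$ be the augmentation ideal of $\Z_p[[L]]=\lim_a(\Z/p^a)[L/p^aL]$. Inverse limits of compact groups are exact, so $\HM^*(\fb)=0$. Since $\fb^n/\fb^{n+1}=S^n\otimes\Z_p$, we obtain isomorphisms
\[
\HM^s(\mathrm{Id})\otimes\Z_p\cong\HM^{s+1}(\fb^2).
\]
Let $\xi\in\HM^1(\fb^2)$ be the image of $1$. Then $\HM^{2m+1}(\fb^2)$ is generated over $\Z_p$ by $\xi\tau_m$.

For $n\ge2$, the group $\HM^*(S^n)$ lies in odd degrees. So the groups $\HM^{2m+1}(\fb^n)$ form a filtration of $\HM^{2m+1}(\fb^2)$ with graded pieces $\HM^{2m+1}(S^n)$. We may assume that $n=p^h$ divides $m$, since otherwise the target in the lemma is zero. Then $\HM^{2m+1}(\fb^n)$ has index $p^{h-1}$, so it is generated by $p^{h-1}\xi\tau_m$. The same reasoning with $m=0$ shows that $p^{h-1}\xi\in\HM^1(\fb^n)$. Passing to $\fb^n/\fb^{n+1}$ proves the lemma.
\end{proof}

Let $\Z\{L\}$ be the free $\delta$-algebra over $\Z_{(p)}$ on the abelian group $L$. It is the polynomial ring on the elements $\delta^j\ell$, for $j\ge0$ and $\ell$ in a basis of $L$. Each $\ell\mapsto\vphi^h(\ell)$ is a morphism $\mathrm{Id}\to\Z\{-\}$.

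\begin{lemsub}\label{lem:free}
The group $\HM^s(\Z\{-\})$ vanishes for odd $s$. The map $\vphi^h\mapsto\vphi^h\tau_m$ induces isomorphisms
\[
\Z_{(p)}[\vphi]\cong\HM^0(\Z\{-\}),\qquad \Z_{(p)}[\vphi]/(p,\vphi)^{v(m)}\cong\HM^{2m}(\Z\{-\})\quad(m\ge1).
\]
\end{lemsub}

\begin{proof}
Giving $\delta^j\ell$ weight $p^j$ defines a functorial grading. Let $\fa$ be the augmentation ideal. Then $\fa/\fa^2=\bigoplus_j\delta^jL$ is a sum of copies of $\mathrm{Id}$. The $\fa$-adic filtration is finite in each weight, and its graded pieces are sums of functors $\bigotimes_jS^{a_j}(\delta^jL)$. By Theorem~\ref{thm:FP}, such a functor contributes only if exactly one $a_j$ is non-zero and this $a_j$ is a power of $p$. So only the weights $p^h$ contribute.

In weight $p^h$ we have an exact sequence
\[
0\to U_h\to\Z\{-\}_{p^h}\to\mathrm{Id}\to0,
\]
where $U_h$ is the part lying in $\fa^2$. The contributing pieces of $U_h$ are $S^p,\dots,S^{p^h}$, once each. Hence $\HM^*(U_h)$ lies in odd degrees, and $\HM^{2m+1}(U_h)$ has order $p^{\min(h,v(m))}$. By Lemma~\ref{lem:onto}, this group equals $\HM^1(U_h)\tau_m$. We have exact sequences
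\begin{multline*}
0\to\HM^{2m}(\Z\{-\}_{p^h})\to\HM^{2m}(\mathrm{Id})\xrightarrow{\ \partial\ }\HM^{2m+1}(U_h)\\
\to\HM^{2m+1}(\Z\{-\}_{p^h})\to0 .
\end{multline*}
The first map sends $\vphi^h\tau_m$ to $p^h\tau_m$, because $\vphi^h(\ell)\equiv p^h\delta^h\ell\pmod{\fa^2}$.

Take $m=0$. The morphism $\vphi^h$ is not divisible by $p$, since $\vphi^h(\ell)\equiv\ell^{p^h}\pmod p$. So it generates $\HM^0(\Z\{-\}_{p^h})$. Thus $\partial(1)$ has order $p^h$, and it generates $\HM^1(U_h)$. For general $m$, it follows that $\partial(\tau_m)=\partial(1)\tau_m$ generates $\HM^{2m+1}(U_h)$. So $\partial$ is surjective, and its kernel is generated by $p^h\tau_m$. Summing over $h$ gives the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ring}}
Write $\UU=\UU_1\oplus\UU_2$, with $\UU_1=B'$ and $\UU_2=B$. Put $\Sig\{L\}=\Sig\otimes\Z\{L\}$ and
\[
\Sig\{L\}'=E\,\Sig\{L\}+\Sig\,\vphi(\Sig\{L\}).
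\]
This is a $\delta$-subalgebra by \eqref{eq:delta}. The functor $\Hom(L,\UU_1)$ is represented by the $\delta$-pair $(\Sig\{L\},\Sig\{L\})$, and $\Hom(L,\UU_2)$ is represented by $(\Sig\{L\}',\Sig\{L\})$. So \eqref{eq:BD}, applied to presheaves, gives
\[
\Ext^*(\UU_j,\UU_i)=
\begin{cases}
\HM^*(\Sig\{-\})&\text{if }(i,j)\ne(1,2),\\
\HM^*(\Sig\{-\}')&\text{if }(i,j)=(1,2).
\end{cases}
\]
Put $v=v(m)$, and read the $v$th power of an ideal as zero when $m=0$. By Lemma~\ref{lem:free}, in the first case we get $D/\fm^v$ in degree $2m$ and zero in odd degrees.

For the second case, note that $\vphi$ is injective on $\Z\{L\}$. So there is an exact sequence
\[
0\to\Sig\{L\}\xrightarrow{\ E\ }\Sig\{L\}'\to\OK\otimes\Z\{L\}\to0,
\]
whose last map sends $\vphi(x)$ to $1\otimes x$ for $x\in\Z\{L\}$. By Lemma~\ref{lem:free}, the odd cohomology vanishes, and we get exact sequences
\[
0\to D/\fm^v\to\HM^{2m}(\Sig\{-\}')\to\OK\otimes\Z_{(p)}[\vphi]/(p,\vphi)^v\to0 .
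\]
The map $\lambda\mapsto\lambda\tau_m$ from $\fn$ to the middle term kills $\fn\fm^v$, since $\fm^v$ kills $\tau_m$ on $\UU_2$. It is compatible with the exact sequence
\[
D/\fm^v\xrightarrow{\ E\ }\fn/\fn\fm^v\to\fn/(ED+\fn\fm^v)\to0 .
\]
The last term here is $\bigoplus_{h\ge0}(\OK/p^{\max(v-h,0)})\vphi^{h+1}$. The induced maps on the outer terms are thus bijective, and hence so is the map on the middle terms. Finally $\tau_m$ commutes with $\Lambda$ by \S\ref{ss:BD}, so we have an isomorphism of bimodules.\qed

\subsection{Abelian schemes}\label{ss:abelian}
Let $A$ be an abelian scheme of relative dimension $g$ over $\OK$. Put $\gM=\gM_{A[p^\infty]}$, viewed as a $\Lambda$-module, and write $M$ for its second component $H^1(A,\Delta)$.

\begin{lemsub}\label{lem:abelian}
We have $\Ext^1(A,\DD)=\gM$, and $\Ext^{2m}(A,\DD)=0$ for all $m$. For $m\ge1$, the class $\tau_m$ induces an isomorphism $\gM/\gJ_{v(m)}\gM\cong\Ext^{2m+1}(A,\DD)$.
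\end{lemsub}

\begin{proof}
Put $\cH^n(L)=H^n(\Hom(L,A),\DD)$. By \eqref{eq:BD} there is a spectral sequence of $\Lambda$-modules
\[
\HM^s(\cH^n)\Longrightarrow\Ext^{s+n}(A,\DD).
\]

\emph{Step 1: the functors $\cH^n$.} Let $\fg=H^1(A,\OO)\subset M/E$. It contains $\fn M/EM$, because $\vphi(\Delta)\subset\Delta'$. Both are direct summands of rank $g$, so they are equal.

By Theorem~\ref{thm:ALB}(3), the second component of $\cH^n$ is $\bigwedge^n_\Sig(M\otimes L)$. Multiplication by $E=\eps\iota$ is injective on it, and hence so is $\iota$. Therefore the sequence $0\to\Delta\xrightarrow{\iota}\Delta'\to\OO\to0$ gives exact sequences
\begin{equation}\label{eq:rows}
0\to\textstyle\bigwedge^n_\Sig(M\otimes L)\xrightarrow{\ \iota\ }\cH^n(L)_1\to\bigwedge^n_{\OK}(\fg\otimes L)\to0 .
\end{equation}
On the quotient, $\eps$ induces the map coming from the inclusion $\fg\subset M/E$. The composite of $f$ with the projection onto the quotient comes from the surjection $\vphi^*M\to\fg$. Both statements hold because the corresponding maps of sheaves are ring homomorphisms. In particular $\cH^0$ is constant and $\cH^1(L)=\gM\otimes L$.

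\emph{Step 2: the terms of the spectral sequence.} Row $0$ vanishes. Row $1$ is $\gM\otimes\Z/m$ in total degree $2m+1$, and is zero in even total degrees.

Let $n\ge2$. Let $R_0$ be $\Sig$ or $\OK$, and let $P$ be a finite free $R_0$-module. By Theorem~\ref{thm:FP}(1), the functor $P\mapsto\HM^s(\bigwedge^n_{R_0}(P\otimes-))$ is additive. Its value on $R_0$ is $R_0\otimes\HM^s(\bigwedge^n)$, on which the endomorphism $a$ of $R_0$ induces multiplication by $a^n$. So this functor is zero unless $n=p^h$ and $s+n=2m$ with $m\ge1$ and $p^h\mid m$. In that case it is the Frobenius twist $P\mapsto(P/p)^{(p^h)}$.

Fix $m\ge1$ and put $v=v(m)$. The rows $n\ge2$ contribute only in even total degrees. In total degree $2m$ they contribute $\Lambda$-modules $N^h$ for $1\le h\le v$. By \eqref{eq:rows}, we have $N^h_2=(M/p)^{(p^h)}$ and an exact sequence
\[
0\to N^h_2\xrightarrow{\ \iota\ }N^h_1\to(\fg/p)^{(p^h)}\to0 .
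\]
The inclusion $\fg\subset M/E$ and the surjection $\vphi^*M/E\to\fg$ are split, so they remain injective and surjective after twisting. Also $E$ is injective on $N^h_2$. Therefore $X=N^h$ satisfies
\begin{equation}\label{eq:two}
\eps:X_1\to X_2\ \text{ is injective},\qquad X_1=\iota(X_2)+\Sig f(X_2).
\end{equation}

Separate row $1$ from the rows $n\ge2$ by truncation. By parity we get $\Hom(A,\DD)=0$ and $\Ext^1(A,\DD)=\gM$, and an exact sequence
\begin{equation}\label{eq:four}
0\to\Ext^{2m}(A,\DD)\to N\xrightarrow{\ \partial\ }\gM/p^v\xrightarrow{\ \tau_m\ }\Ext^{2m+1}(A,\DD)\to0 .
\end{equation}
Here $N$ is a successive extension of $N^1,\dots,N^v$. It satisfies \eqref{eq:two}, since both conditions pass to extensions.

\emph{Step 3: relations.} Let $x\in\gM=\Ext^1(A,\DD)$ and $\lambda\in\gJ_v$. By \S\ref{ss:BD} we have $(\lambda x)\circ\tau_m=(\lambda\tau_m)\circ x$. This is zero by Proposition~\ref{prop:ring}, since the class $\tau_m$ on $\DD$ is the image of the class $\tau_m$ on $\UU$. So the image of $\partial$ contains $\gJ_v\gM/p^v\gM$.

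In particular the cokernel $Q$ of $\partial_2:N_2\to M/p^v$ is a quotient of $M/\fm^vM$, which has finite length. Thus $\partial_2$ is surjective after localizing at the prime $(p)$ of $\Sig$. There both sides have length $2gv$, so the localization is bijective. Since $N_2$ has no $u$-torsion, $\partial_2$ is injective.

\emph{Step 4: lengths.} Let $d$ be the length of $M/\fm M$. For a $D$-module $Y$ such that $\vphi^*Y\to Y$ has kernel and cokernel of finite length, put
\[
\chi(Y)=\len\coker(\vphi^*Y\to Y)-\len\ker(\vphi^*Y\to Y).
\]
This is additive in short exact sequences. Since $\vphi^*$ multiplies lengths by $p$, we have
\[
\chi(M/p^v)=vd,\qquad\chi(N^h_2)=p^hd,\qquad\chi(Q)=(1-p)\len Q .
\]
It follows that
\[
\len Q=\sum_{h=1}^v(1+p+\dots+p^{h-1})\,d .
\]
On the other hand, filter $M/\fm^vM$ by powers of $p$. The graded pieces are quotients of the modules $M/(pM+\Sig\vphi^hM)$ for $1\le h\le v$, and these have length $(1+p+\dots+p^{h-1})d$. So the surjection $M/\fm^vM\to Q$ is bijective.

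Thus $\partial_2$ is injective with image $\fm^vM/p^vM$. By the first condition in \eqref{eq:two}, the map $\partial$ is injective. By the second, its image is generated by its second component, so it equals $\gJ_v\gM/p^v\gM$ by Lemma~\ref{lem:tor}. Now \eqref{eq:four} proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:induced}}
For any group $G$ we have $\Hom(G,\DD)=0$, since $\DD$ is $p$-torsion free. So $\bM(G)\in\bD^{\ge0}$.

Let $A$ be an abelian scheme. Multiplication by $p$ is invertible on the sheaf $A/A[p^\infty]$, so $\bM(A)=\bM(A[p^\infty])$. By Proposition~\ref{prop:ring} and Lemma~\ref{lem:tor}, the complex $\Ls\Lot_\Lambda\gM_{A[p^\infty]}$ has no odd cohomology, and its cohomology in degree $2m$ is $\Lb_{v(m)}\tau_m\otimes_\Lambda\gM_{A[p^\infty]}$. So Lemma~\ref{lem:abelian} is exactly the proposition for $A[p^\infty]$.

Let $G$ be finite. Raynaud's theorem gives an exact sequence $0\to G\to A\to A'\to0$ with $A$ and $A'$ abelian schemes. As $H^1\bM(A')=0$, we get
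\[
H^0\bM(G)=\gM_{A[p^\infty]}/\gM_{A'[p^\infty]}=\gM_G .
\]
The map $\alpha_G$ is then an isomorphism, because it is one for $A[p^\infty]$ and $A'[p^\infty]$. We also have $H^1\bM(G)=0$, since $H^1\bM(A)=0$ and $H^2\bM(A')=0$. The latter group vanishes because $\Lb_{v(1)}=0$.

Let $G$ be $p$-divisible. The complex $\bM(G)$ is derived $p$-complete, and its reduction modulo $p$ is $\bM(G[p])$. The group $H^1\bM(G)/p$ embeds in $H^1\bM(G[p])=0$, so $H^1\bM(G)=0$. Hence $X=H^0\bM(G)$ is $p$-complete and $p$-torsion free, with $X/p=\gM_{G[p]}$. It follows that $X$ is a free object of $\Kis$, and it equals $\gM_G$ by Theorem~\ref{thm:ALB}(2). The source of $\alpha_G$ has finitely generated cohomology over $\Sig$ in each degree, so it is derived $p$-complete too. The reduction of $\alpha_G$ modulo $p$ is the isomorphism $\alpha_{G[p]}$. So $\alpha_G$ is an isomorphism.\qed

\subsection{Proof of Proposition~\ref{prop:tate}}
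The equality $\gM_H=\Hom(T_pH,\DD)$ follows from $\RHom(V_pH,\DD)=0$. For the rest, we first pass from relative to absolute prismatic cohomology. The argument is a contraction argument of the kind used in \cite{Lau} and \cite{MM}.

Let $R$ be large, and choose compatible $p$-power roots of $\pi$ in $R$. They define an element $b=[\pi^\flat]$ of $B=\Delta_R$, and $u\mapsto b$ makes $B$ a prism over $(\Sig,E)$. So we get a map $s:\Delta(R)\to B$ of prisms over $\Sig$. Let $B'\subset B$ be the preimage of $R\subset B/E$.

\begin{lemsub}\label{lem:contract}
For a free $\gM\in\Kis$, the map $s$ induces an isomorphism
\[
\RHom_\Lambda(\gM,\DD(R))\cong\RHom_\Lambda(\gM,(B',B)).
\]
\end{lemsub}

\begin{proof}
Put $P=\Delta(R)$ and $J=\ker s$. The two universal properties show that $P$ is the prismatic envelope $B[u]\{(u-b)/E(b)\}^\wedge$ of \cite[Proposition~3.13]{BS}. In this ring $E=E(u)$ is a unit multiple of $E(b)$. Put $w=(u-b)/E$, and let $w_n$ be its Witt coordinates, so that
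\[
\vphi^n(w)=\sum_{j\le n}p^jw_j^{p^{n-j}} .
\]
Then $J$ is the closure of the ideal generated by the $w_n$. The sequence $(p,u)$ is regular on $B$, so $J\cap(p,u)P=(p,u)J$. Similarly $J\cap EP=EJ$.

We claim that $\vphi(w_n)=Ey_n$ with $y_n\in(p,u)J$. Apply $\vphi^{n+1}$ to $Ew=u-b$. This gives
\[
\vphi^{n+1}(E)\sum_{j\le n}p^j\vphi(w_j)^{p^{n-j}}=u^{p^{n+1}}-b^{p^{n+1}}\equiv p^{n+1}u^{p^{n+1}-1}Ew\pmod{E^2}.
\]
By induction, the terms with $j<n$ are divisible by $E^2$. Modulo $E$, the element $\vphi^{n+1}(E)$ is $p$ times a unit. Since $P/E$ is $p$-torsion free, reducing modulo $E$ shows that $\vphi(w_n)=Ey_n$ for some $y_n\in J$. Now divide the congruence by $E$ and reduce again. We find that $y_n$ is congruent modulo $E$ to a unit times $u^{p^{n+1}-1}w$. This proves the claim.

By continuity $\vphi(J)\subset EJ$, so $\psi=\vphi/E$ is a semilinear endomorphism of $J$. As $J=\sum_nPw_n+(p,u)J$, the claim gives $\psi(J)\subset(p,u)J$.

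The map $\DD(R)\to(B',B)$ is surjective with kernel $(EJ,J)$. Consider the complex \eqref{eq:complex} for this kernel. Identify both of its terms with $\Hom(\vphi^*\gM,J)$, the first by $a\mapsto c=aF/E$ and the second by dividing by $E$. In terms of matrices, the differential becomes $c\mapsto c-\psi(cV)$. This is bijective, since $\psi^n(J)\subset(p,u)^nJ$ and $J$ is $(p,u)$-adically complete.
\end{proof}

Now let $\gM=\gM_H$. The prismatic Dieudonn\'e module of $H_R$ is $\gM_B=B\otimes_\Sig\gM$. By Lemma~\ref{lem:contract} and Theorem~\ref{thm:ALB}(1), evaluation gives
\[
T_pH(R)=\Hom(\Q_p/\Z_p,H_R)\cong\Hom_{B,\vphi}(\gM_B,B)\cong\Hom_\Lambda(\gM,\DD(R)).
\]
It remains to show that the differential of \eqref{eq:complex} for $\DD$ is surjective as a map of sheaves. By the lemma, it suffices to show that any $c\in\Hom_\Sig(\vphi^*\gM,B')$ becomes a coboundary after replacing $R$ by a cover.

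Let $N=B\oplus\gM_B$, with Frobenius matrix $\left(\begin{smallmatrix}1&c\\0&F\end{smallmatrix}\right)$. The cokernel of this matrix is killed by $E$. Modulo $E$ the matrix has entries in $R$, and its cokernel over $R$ is the free module $R\otimes\coker F$. So the image of $\vphi_N$ in $N/E$, which is the $R$-span of the columns, is a direct summand of the $R$-span of the basis. Hence $N$ is admissible. By Theorem~\ref{thm:ALB}(1), the inclusion $B\to N$ comes from a homomorphism $G'\to\Q_p/\Z_p$ of $p$-divisible groups over $R$.

Let $Y\subset T_pG'$ be the fiber over $1\in\Z_p$. It is an inverse limit of open and closed subschemes of the finite syntomic schemes $G'[p^n]$. It has a point over every geometric point $\kappa$ of $\operatorname{Spec}R/p$. Indeed, the corresponding copy of $W(\kappa)$ is a saturated unit-root submodule of a Dieudonn\'e module over an algebraically closed field, so it is a direct summand. Thus the $p$-completed coordinate ring of $Y$ is a quasi-syntomic cover of $R$.

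Replace $R$ by a large ring covering this one. Then $G'\to\Q_p/\Z_p$ has a section, so there is a $\vphi$-equivariant retraction $(1,a):N\to B$. Equivariance says that $c+aF=a^\vphi$. This implies $a(\fn\gM)\subset B'$, and $c$ is the coboundary of $-a$.\qed

\end{document}
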